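# The discrepancy of a typical Kronecker sequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, in measure, for the discrepancy of the sequence $n\alpha \bmod 1$ in every dimension $d\ge2$. The first $N$ points have discrepancy $(c_d+o(1))(\log N)^d\log\log N$ with an explicit constant; for example, $c_2=1/(12\zeta(3))$. We also prove a Cauchy limit law for the counting error in every fixed parallelepiped, when only $\alpha$ is random. The main new tool is an entropy inequality that gives cancellation among small divisors, uniformly over all boxes.

## 1. Introduction

Let $\alpha$ be uniformly distributed in $[0,1)^d$. Björklund and Gorodnik [BG] asked which probabilistic laws govern Diophantine counting functions. They proved a central limit theorem for the visits of $n\alpha$ to boxes of volume $\asymp 1/n$; see [BFG] for a multiplicative version. We treat the classical form of the problem, in which the boxes do not shrink. Put
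$$D_N(B)=\#\{(n,m)\in\mathbb Z\times\mathbb Z^d:\ 1\le n\le N,\ n\alpha+m\in B\}-N\operatorname{vol}B,\qquad \Delta_N=\sup_B|D_N(B)|,$$
where the supremum is over all boxes $B=\prod[a_i,b_i)\subset[0,1)^d$.

### Previous results

For $d=1$, Kesten proved two theorems by means of continued fractions.

1. $\Delta_N/(\log N\log\log N)\to2/\pi^2$ in measure [K2].
2. For a randomly translated interval $B$, the ratio $D_N(B)/\log N$ has a Cauchy limit [K1].

For $d\ge2$, Schmidt [Sc] proved that $\Delta_N\ll(\log N)^{d+1+\varepsilon}$ almost surely. Beck [Be] proved that, for increasing $F$, one has $\Delta_N\ll(\log N)^dF(\log\log N)$ almost surely if and only if $\sum1/F(n)<\infty$. His lower bound concerns a subsequence of $N$ that depends on $\alpha$. To my knowledge, neither an asymptotic formula nor the exact order of $\Delta_N$ in measure was known for any $d\ge2$. Dolgopyat and Fayad [DF1, §3.2] asked whether $\Delta_N/(\log N)^d$ converges in distribution.

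In [DF2] they proved a Cauchy law for $D_N(B)/(\log N)^d$ when the box is randomly translated, resized and sheared. In [DF1, §3.2] they asked whether this holds (a) for a fixed shape and (b) for a fixed starting point. Work in progress on (a), using equidistribution of affine lattices, has been announced [An]. Question (b) goes back to Kesten in dimension one; see [Bo].

### New results

Throughout, $d\ge2$, $N$ is large, and
$$T=\log N,\qquad L=\log\log N,\qquad \Xi=T^d\sqrt{L\log L}.$$
We write $X_N=O_{\mathbb P}(a_N)$ if $X_N/a_N$ is tight. Define $E_n$ by $\sec x+\tan x=\sum E_nx^n/n!$.

**Theorem A.** *For every $d\ge2$,*
$$\Delta_N=\frac{E_{d+1}}{2\,d!\,(d+1)!\,\zeta(d+1)}\,(\log N)^d\log\log N+O_{\mathbb P}(\Xi).$$
*Moreover,*
$$\max_{M\le N}\Delta_M=\frac{E_d}{2\,(d!)^2\,\zeta(d+1)}\,(\log N)^d\log\log N+O_{\mathbb P}(\Xi),\qquad \min_{N/2\le M\le N}\Delta_M=O_{\mathbb P}(\Xi).$$

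Next let $C=x+A[0,1)^d$, with arbitrary $x\in\mathbb R^d$ and $A\in GL_d(\mathbb R)$. For $k\in\mathbb Z^d$ put $\bar k=A^{\mathsf T}k$ and $y(k)=(k\cdot x,\bar k)\in\mathbb T^{d+1}$, where $\mathbb T=\mathbb R/\mathbb Z$. Let $\nu_a$ be the Haar probability measure on the closure of $y(a\mathbb Z^d)$. Let $\nu=\sum_{a\ge1}\mu(a)a^{-d-1}\nu_a$, with $\mu$ the Möbius function; we shall see that $\nu$ is a positive measure. With $e(t)=e^{2\pi it}$, put
$$\Psi_m(y,u)=e(-my_0)\,\frac{1-e(-mu)}{2\pi im}\prod_{j=1}^d\frac{1-e(-my_j)}{2\pi im},\qquad \Psi=\sum_{m\ne0}\Psi_m .$$

**Theorem B.** *For every $d\ge2$, every parallelepiped $C$ and every $\xi\in\mathbb R$,*
$$\mathbb E\exp\Big(\frac{i\xi D_N(C)}{(\log N)^d}\Big)\to e^{-\rho|\xi|},\qquad \rho=\frac{2^{d-1}\pi}{d!}\int\!\!\int_0^1|\Psi(y,u)|\,du\,d\nu(y).$$
*One has $\rho>0$ if and only if some $k\in\mathbb Z^d$ has all $\bar k_j\notin\mathbb Z$. This holds for every axis-parallel box with sides shorter than $1$.*

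Theorem B answers (a) and (b) simultaneously for boxes in dimension $d\ge2$.

### Method

The discrepancy is governed by the resonances $k$ with $|k_1\cdots k_d|\,\|k\cdot\alpha\|\le1$. Each dyadic range of this product could contribute about $T^d$. Resonances with product below about $T^{1-d}$ are so sparse that one box can align all their phases, and they give the main term. The difficulty is to show that no box can align the remaining ones. This is done in §§4–5.

The expansion in §3 is in the spirit of Beck [Be] and Skriganov [Sk]. The entropy argument was suggested by the joinings theorem of Einsiedler and Lindenstrauss [EL], and its choice of scale resembles Tao's entropy decrement [Ta]. The reduction of a Cauchy law to a Poisson law follows [DF2]. No results from these papers are used.

Implied constants depend on $d$, and in §7 also on $C$.

## 2. Preliminaries

For $z=(p,k)\in\mathbb Z\times\mathbb Z^d$ put
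$$v(z)=(v_0,\dots,v_d)=(p-k\cdot\alpha,\,k),\qquad \operatorname{Nm}z=v_0v_1\cdots v_d,\qquad P(k)=\prod_i\max(1,|k_i|).$$
The vectors $v(z)$ form the lattice $\Lambda$ dual to $\Gamma=\{(n,n\alpha+m)\}$. For $k\ne0$ write $k=gk^*$ with $g=\gcd k$, and put $\kappa(k)=\varphi(g)/g=\sum_{a\mid g}\mu(a)/a$.

**Lemma 1.** (a) *Let $k\neq0$ and $F\in L^1(\mathbb R)$. The sum $\sum_pF(p-k\cdot\alpha)$ has mean $\int F$. Restricted to primitive $(p,k)$, it has mean $\kappa(k)\int F$. Both sums are functions of $k^*\cdot\alpha\bmod1$, and such functions are independent for two non-parallel $k$.*

(b) *Suppose that $k,k'\neq0$ and $k'$ is not a negative multiple of $k$. The expected number of pairs of distinct primitive vectors $(p,k),(p',k')$ with $|v_0|\le\theta$ and $|v_0'|\le\theta'$ is at most $8\theta\theta'$.*

*Proof.* Surjective homomorphisms of tori preserve Haar measure. This gives (a), and also (b) for non-parallel vectors.

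Let $k=ak^*$ and $k'=bk^*$. Each class of $(p,p')$ in $\mathbb Z^2/\mathbb Z(a,b)$ contributes at most $2\min(\theta/a,\theta'/b)$. It contributes only if $0<|bp-ap'|\le b\theta+a\theta'$. The integer $bp-ap'$ is a multiple of $\gcd(a,b)$, and each multiple arises from $\gcd(a,b)$ classes. So at most $2(b\theta+a\theta')$ classes contribute. ∎

Let $\mathcal K$ be the set of $k$ with $k_1>0$, $k_2\cdots k_d\ne0$ and $P(k)\le N$. Expanding $\kappa$ gives
$$\sum_{k\in\mathcal K}\frac1{P(k)}\ll T^d,\qquad \sum_{k\in\mathcal K}\frac{\kappa(k)}{P(k)}=\frac{2^{d-1}T^d}{d!\,\zeta(d+1)}+O(T^{d-1}).\tag{1}$$
A *resonance* is a primitive $z=(p,k)$ with $k\in\mathcal K$ and $|\operatorname{Nm}z|\le1$. Let $\mathcal R$ be the set of resonances, and put $J=\lfloor\log_2N\rfloor$.

Fix an even smooth function $\psi$ that equals $1$ on $[-\frac12,\frac12]$, vanishes outside $(-1,1)$, and is non-increasing on $[0,\infty)$. Let $S_K$ be the Fourier multiplier with symbol $\psi(\xi/K)$. Its kernel decays rapidly, so for every interval $I$ and every $x$,
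$$|1_I-S_K1_I|(x)\ll b_{I,K}(x):=\sum_{a\in\partial I}(1+K|x-a|)^{-2}.\tag{2}$$

## 3. Expansion over resonances

For $M\le N$ and a box $B=I_1\times\dots\times I_d\subset[0,1)^d$, put $I_0=[\frac12,M+\frac12]$ and $Q=I_0\times B$. Then $D_M(B)=\#(\Gamma\cap Q)-\operatorname{vol}Q$. For $z\in\mathcal R$ put
$$G_z(Q)=\sum_{m\ne0}\widehat{1_Q}(mv(z)).$$

**Proposition 2.** $\displaystyle\ \mathbb E\sup_{M\le N,\,B}\Big|D_M(B)-\sum_{z\in\mathcal R}G_z(Q)\Big|\ll T^d.$

*Proof.* Put $V_0=S_1$ and $V_j=S_{2^j}-S_{2^{j-1}}$ for $j\ge1$. For $1\le i\le d$ we have $|V_j1_{I_i}|\ll b_{I_i,2^j}$ and $1_{I_i}\ll b_{I_i,1}$. For $j\in\mathbb Z_{\ge0}^d$ write $|j|=\sum j_i$ and $V_j1_B=\bigotimes_iV_{j_i}1_{I_i}$. Define the Schwartz function
$$F_Q=\sum_{|j|\le J}(S_{2^{-|j|}}1_{I_0})\otimes V_j1_B.$$
By telescoping, $1_B-\sum_{|j|\le J}V_j1_B$ equals
$$\sum_{i=1}^d\ \sum_{j_1+\dots+j_{i-1}\le J}\ \bigotimes_{l<i}V_{j_l}1_{I_l}\otimes(1-S_{2^{J-j_1-\dots-j_{i-1}}})1_{I_i}\otimes\bigotimes_{l>i}1_{I_l}.$$
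Since $1_{I_0}\ll b_{I_0,2^{-J}}$, it follows from (2) that
$$|1_Q-F_Q|\ll\sum_{|j|\le J}b_{I_0,2^{-|j|}}\otimes\bigotimes_{i=1}^d b_{I_i,2^{j_i}}.$$
The function $(1+|x|)^{-2}$ is comparable to its convolution with the Fejér kernel, whose Fourier transform is supported in $[-1,1]$. Poisson summation therefore gives
$$\sum_\Gamma|1_Q-F_Q|\ll\sum_{|j|\le J}\#\{v\in\Lambda:\ |v_0|\le2^{-|j|},\ |v_i|\le2^{j_i}\ (i\ge1)\}.$$
The right side does not depend on $Q$, and its mean is $O(T^d)$ by Lemma 1.

Next, $\sum_\Gamma F_Q=\sum_{v\in\Lambda}\eta(v)\widehat{1_Q}(v)$, where $0\le\eta\le1$ is the symbol defining $F_Q$. The symbols of the $V_j$ form a partition of unity, and only those with $P(k)\le2^{|j|}\le4^dP(k)$ can be nonzero at $k$. Hence $\eta(v)=0$ unless $P(k)\le N$ and $|v_0|P(k)<1$. Also $\eta(v)=1$ when both $P(k)/N$ and $|v_0|P(k)$ are at most $4^{-d}/2$.

The only term with $k=0$ is $v=0$, which gives $\operatorname{vol}Q$. For the other terms we use
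$$|\widehat{1_Q}(v)|\ll P(k)^{-1}\min(N,|v_0|^{-1}).$$
Summed over the terms with some $k_i=0$, this bound has mean $O(T^{d-1}\cdot T)$.

All remaining terms have the form $mv(z)$ with $z\in\mathcal R$. For these,
$$1-\eta(mv)\ll(|m|^{d+1}|\operatorname{Nm}z|)^{1/4}+(|m|^dP(k)/N)^{1/4}.$$
Since $\sum|m|^{-3d/4}<\infty$, replacing $\eta$ by $1$ costs
$$\ll\sum_{z\in\mathcal R}\Big(|\operatorname{Nm}z|^{-3/4}+\Big(\frac{P(k)}N\Big)^{1/4}\frac{\min(N,|v_0|^{-1})}{P(k)}\Big).$$
By Lemma 1 this too has mean $O(T^d)$. ∎

## 4. An entropy inequality

In this section $\chi=\chi_\alpha:\mathbb Z^{d+1}\to\mathbb T$ is a homomorphism that depends on $\alpha$ in an **arbitrary** measurable way. All estimates are uniform in $\chi$.

Let
$$\mathcal T=\Big\{t=(t_0,\dots,t_d)\in\mathbb Z^{d+1}:\ \sum_{i=0}^d t_i=0,\ t_1,\dots,t_d\ge0\Big\},\qquad \mathcal T_J=\{t\in\mathcal T:-t_0\le J\}.$$
Put $\tau(t)=t_1-t_0$ and $\|z\|_{t,\alpha}=\max_i2^{-t_i}|v_i(z)|$. Changing $\alpha_1$ by at most $2^{-\tau(t)}$ changes this norm by a factor of at most $2$.

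Let $\alpha^{(\sigma)}$ be $\alpha$ with $\alpha_1$ truncated to $\sigma$ binary digits, and let $\mathcal F_\sigma$ be the $\sigma$-algebra it generates. Thus $\alpha_2,\dots,\alpha_d$ are always known exactly.

For $t\in\mathcal T$ choose a basis $z_0(t),\dots,z_d(t)$ of $\mathbb Z^{d+1}$ that minimizes
$$h_t=\max_j\|z_j(t)\|_{t,\alpha^{(\tau(t))}},$$
breaking ties by a fixed enumeration. This basis is $\mathcal F_{\tau(t)}$-measurable. We need two facts about it.

First, evaluate $v$ at $\alpha$, or at any $\alpha^{(\sigma)}$ with $\sigma\ge\tau(t)$. The matrix $(2^{-t_i}v_i(z_j(t)))_{i,j}$ has determinant $\pm1$, so
$$\text{its entries are }O(h_t)\text{ and those of its inverse are }O(h_t^d).\tag{3}$$

Second, let $\lambda_1$ be the least value of $\|z\|_{t,\alpha}$ over $z\ne0$. Minkowski's second theorem gives $1\ll h_t\ll\lambda_1^{-d}$. Lemma 1(a) gives $\mathbb P(\lambda_1<\varepsilon)\ll\varepsilon$ for $\varepsilon<1$. Hence
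$$\mathbb P(h_t>X)\ll X^{-1/d}.\tag{4}$$

We record the first $r$ binary digits of $\chi$ on this basis:
$$Y(t,r)=\big(\lfloor2^r\{\chi(z_j(t))\}\rfloor\big)_{0\le j\le d}.$$
Write $R=(d+1)r$, let $H$ denote Shannon entropy, and put
$$f(t,r)=H(Y(t,r)\mid\mathcal F_{\tau(t)}),\qquad I(t,r)=f(t,r)-H(Y(t,r)\mid\mathcal F_{\tau(t)+R}).$$
Then $0\le I\le f\ll r$. The quantity $I(t,r)$ is the information that $Y(t,r)$ carries about the next $R$ digits of $\alpha_1$. Let $\bar f(r)$ and $\bar I(r)$ be the averages over $t\in\mathcal T_J$.

**Proposition 3.** $\displaystyle\sum_{r=1,2,4,\dots;\ r\le J}\bar I(r)/r\ll1.$

*Proof.* Let $e_0,\dots,e_d$ be the standard basis. Put $u_i=Re_i-r(1,\dots,1)$ for $i=1,2$; here we use $d\ge2$. Take $t\in\mathcal T$ with $t_1,\dots,t_d\ge2r$, and set
$$t'=t+u_1,\qquad t''=t+u_2,\qquad t'''=t+u_1+u_2,\qquad \sigma=\tau(t)+R.$$
These points lie in $\mathcal T$, and $\tau(t')=\tau(t''')=\tau(t'')+R=\sigma$. We claim that
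$$H\big(Y(t''',2r)\mid Y(t',r),\,Y(t'',r),\,\mathcal F_\sigma\big)\ll1.\tag{5}$$

Fix $\alpha^{(\sigma)}$. This fixes the bases at all four points, and also $h=\max(2,h_t,h_{t'},h_{t''},h_{t'''})$. Let $w(z)=(2^{-t_i}v_i(z))_i$, evaluated at $\alpha^{(\sigma)}$, and let $\Gamma'$ be the lattice dual to $w(\mathbb Z^{d+1})$. Every homomorphism $\mathbb Z^{d+1}\to\mathbb T$ has the form $z\mapsto x\cdot w(z)$, with $x\in\mathbb R^{d+1}$ unique modulo $\Gamma'$.

Fix one homomorphism $\chi_0$ with given values of $Y(t',r)$ and $Y(t'',r)$, and let $\chi$ be any other. Then $\chi-\chi_0$ has a representative $x$ with $|x\cdot w(z_j(t'))|\le2^{-r}$ for all $j$. By (3) at $t'$ we have $2^{(u_1)_i}|x_i|\ll h^d2^{-r}$, that is,
$$|x_1|\ll h^d2^{-R},\qquad |x_i|\ll h^d\quad(i\ne1).$$
Using $t''$ instead, we find a representative $x'$ with
$$|x_2'|\ll h^d2^{-R},\qquad |x_i'|\ll h^d\quad(i\ne2).$$

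The vector $\gamma=x-x'\in\Gamma'$ is determined by the integers $\gamma\cdot w(z_j(t))$, which are $O(h^{d+1})$. So there are $h^{O(1)}$ possibilities for $\gamma$. Given $\gamma$, the point $x$ lies in a fixed box with sides $O(h^d2^{-R})$ in directions $1$ and $2$, and $O(h^d)$ in the other directions.

The coordinates of $w(z_j(t'''))$ are $O(h2^{R-2r})$ in directions $1$ and $2$, and $O(h2^{-2r})$ in the others. Hence, given $\gamma$, each $\chi(z_j(t'''))$ lies in a fixed arc of length $O(h^{d+1}2^{-2r})$. Altogether $Y(t''',2r)$ has $h^{O(1)}$ possible values. Since $\mathbb E\log h\ll1$ by (4), this proves (5).

By (5) and subadditivity of entropy,
$$\begin{aligned}f(t''',2r)&\le H(Y(t',r)\mid\mathcal F_\sigma)+H(Y(t'',r)\mid\mathcal F_\sigma)+O(1)\\&=f(t',r)+f(t'',r)-I(t'',r)+O(1).\end{aligned}$$
Sum over the admissible $t\in\mathcal T_J$. The range of each of $t',t'',t'''$ differs from $\mathcal T_J$ in $O(rJ^{d-1})$ points. Therefore
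$$\frac{\bar I(r)}{2r}\le\frac{\bar f(r)}r-\frac{\bar f(2r)}{2r}+O\Big(\frac1r+\frac rJ\Big).$$
The sum of this inequality over powers of two telescopes. ∎

## 5. Uniform cancellation

For $\delta=2^{-n}\le1$ let $\mathcal R_\delta=\{z\in\mathcal R:\delta/2<|\operatorname{Nm}z|\le\delta\}$. For a homomorphism $\chi:\mathbb Z^{d+1}\to\mathbb T$ put
$$\Sigma_\delta(\chi)=\sum_{z\in\mathcal R_\delta}\frac{e(\chi(z))}{\operatorname{Nm}z}.$$
Lemma 1 gives the trivial bound $\mathbb E\sup_\chi|\Sigma_\delta(\chi)|\ll T^d$.

**Proposition 4.** *If $\delta=(2^y/T)^{d-1}$ with $y\ge2$, then*
$$\mathbb E\sup_\chi|\Sigma_\delta(\chi)|\ll T^d\sqrt{\frac{\log y}{y}}.$$

*Proof.* We may assume that $y$ is large. The function $\Sigma_\delta$ has mean zero in $\chi$. So $\sup|\Sigma_\delta|$ is at most the sum of the four nonnegative numbers $\sup\operatorname{Re}(i^l\Sigma_\delta)$, $0\le l\le3$. Near-maximizers can be chosen measurably from a countable dense set. It therefore suffices to bound $|\mathbb E\,\Sigma_\delta(\chi_\alpha)|$ for an arbitrary measurable $\chi=\chi_\alpha$.

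**Choice of scale.** By Proposition 3 there is a power of two $r\in[2^{-y/2}T,\,2^{-y/4}T]$ with $\bar I(r)\ll r/y$. Since $2^y\le T$, we have $r\ge\sqrt T$. Also $r^{d-1}\delta\ge1$. Put $K=\lceil\log_2y\rceil$, and note that $K,n\ll L$.

**Localization.** For $j\in\mathcal T$ let $\mathcal K_j=\{k\in\mathcal K:2^{j_i}\le|k_i|<2^{j_i+1}\text{ for }1\le i\le d\}$. For primitive $z=(p,k)$ with $k\in\mathcal K$ put
$$F_z(\alpha)=1_{\delta/2<|\operatorname{Nm}z|\le\delta}\big/\operatorname{Nm}z .$$
For each $j$, the sum of $\mathbb E|F_z|$ over all such $z$ with $k\in\mathcal K_j$ is $O(1)$.

Let $\mathcal U=\{w\in\mathcal T: r/(4d)\le w_i\le r/(2d)\text{ for }1\le i\le d\}$, so that $|\mathcal U|\asymp r^d$. Let $\mathcal Z_t$ be the set of primitive $z$ with $k\in\bigcup_{w\in\mathcal U}\mathcal K_{t+w}$, and put
$$X_t=\sum_{z\in\mathcal Z_t}e(\chi(z))F_z .$$
Every $j\in\mathcal T_J$ with $j_1,\dots,j_d\ge r$ has exactly $|\mathcal U|$ representations as $t+w$ with $t\in\mathcal T_J$ and $w\in\mathcal U$. Hence
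$$\mathbb E\,\Sigma_\delta(\chi)=|\mathcal U|^{-1}\sum_{t\in\mathcal T_J}\mathbb EX_t+O(rT^{d-1}).\tag{6}$$

Fix $t$. If $k\in\mathcal K_{t+w}$, we say that $z$ has *level* $\ell=\tau(t+w)+n$. There are $O(r)$ levels, and each arises from $O(r^{d-1})$ values of $w$. Since $r/4\le\tau(w)\le r$, every level satisfies
$$\tau(t)\le\ell-K<\ell+K\le\tau(t)+R.\tag{7}$$
Let $W_\ell$ be the sum of $|F_z|$ over the $z\in\mathcal Z_t$ of level $\ell$. By Lemma 1,
$$\mathbb EW_\ell^2\ll\delta^{-2}\big((r^{d-1}\delta)^2+r^{d-1}\delta\big)\ll r^{2(d-1)}.\tag{8}$$

**Discretizing the phases.** Put $Y=Y(t,r)$, and let $\chi_Y$ be the homomorphism with $\chi_Y(z_j(t))=2^{-r}Y_j$. If $z\in\mathcal Z_t$ and $F_z\ne0$, then $\|z\|_{t,\alpha}\ll2^{r/2}$. By (3), the coordinates of $z$ in the basis $z_j(t)$ are then $O(h_t^d2^{r/2})$. Thus
$$|e(\chi(z))-e(\chi_Y(z))|\ll\min(1,h_t^d2^{-r/2}).$$
By (4), (8) and Cauchy–Schwarz, replacing $\chi$ by $\chi_Y$ changes $\mathbb EX_t$ by $O(r^d2^{-cr})$ for some $c=c(d)>0$.

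**Martingale differences.** For $z$ of level $\ell$ put
$$\tilde F_z=\mathbb E[F_z\mid\mathcal F_{\ell+K}]-\mathbb E[F_z\mid\mathcal F_{\ell-K}].$$
We claim that for each $k$,
$$\sum_p\mathbb E|F_z-\tilde F_z|\ll2^{-K}/P(k).\tag{9}$$
As a function of $\alpha_1\in\mathbb R$, $F_z$ is supported in the interval $|v_0|\le\delta/P(k)$, whose length is $2\delta/(k_1P(k))\asymp2^{-\ell}$. It has integral zero, and its supremum and total variation are $O(1/\delta)$.

For fixed $\alpha_2,\dots,\alpha_d$, only $O(k_1)$ values of $p$ occur. So replacing $F_z$ by $\mathbb E[F_z\mid\mathcal F_{\ell+K}]$ costs $O(k_12^{-\ell-K}/\delta)=O(2^{-K}/P(k))$ in total.

The function $\mathbb E[F_z\mid\mathcal F_{\ell-K}]$ vanishes unless the supporting interval contains a point of $2^{K-\ell}\mathbb Z\cap[0,1]$. For each such point, the number of $p$ for which this happens has average $2\delta/P(k)$ over $\alpha_2$, because $k_2\ne0$. These terms therefore contribute
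$$\ll2^{\ell-K}\cdot\frac{\delta}{P(k)}\cdot\frac{2^{-\ell}}\delta=\frac{2^{-K}}{P(k)}.$$
This proves (9). Hence replacing every $F_z$ by $\tilde F_z$ costs $O(r^d2^{-K})$.

**Using the entropy bound.** For each possible value $a$ of $Y$ put
$$g_\ell(a)=\sum_{z\in\mathcal Z_t\text{ of level }\ell}e(\chi_a(z))\tilde F_z .$$
The coefficients $e(\chi_a(z))$ are $\mathcal F_{\tau(t)}$-measurable. By (7), $g_\ell(a)$ is $\mathcal F_{\ell+K}$-measurable and has conditional mean zero given $\mathcal F_{\ell-K}$. Moreover,
$$\max_a|g_\ell(a)|\le\mathbb E[W_\ell\mid\mathcal F_{\ell+K}]+\mathbb E[W_\ell\mid\mathcal F_{\ell-K}].$$
Write $\pi_\sigma(a)=\mathbb P(Y=a\mid\mathcal F_\sigma)$. Then
$$\mathbb Eg_\ell(Y)=\mathbb E\sum_ag_\ell(a)\big(\pi_{\ell+K}(a)-\pi_{\ell-K}(a)\big).$$
Cauchy–Schwarz, (8) and Pinsker's inequality give
$$|\mathbb Eg_\ell(Y)|\ll r^{d-1}\big(H(Y\mid\mathcal F_{\ell-K})-H(Y\mid\mathcal F_{\ell+K})\big)^{1/2}.$$
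By (7), these entropy differences sum over $\ell$ to at most $2K\,I(t,r)$. Collecting the estimates,
$$|\mathbb EX_t|\ll r^d\Big(2^{-cr}+2^{-K}+\sqrt{K\,I(t,r)/r}\Big).$$
Insert this in (6). The proposition follows from concavity of the square root, $\bar I(r)\ll r/y$ and $r\le2^{-y/4}T$. ∎

## 6. Proof of Theorem A

### The largest contribution of one resonance

For arcs $A_0,\dots,A_d\subset\mathbb T$ put
$$\Phi(A_0,\dots,A_d)=\sum_{m\ne0}\prod_{i=0}^d\widehat{1_{A_i}}(m)=(1_{A_0}*\dots*1_{A_d})(0)-\prod_{i=0}^d|A_i|.$$
This is a Lipschitz function of the endpoints, since $d\ge2$. If the sides of $Q$ have endpoints $a_i<b_i$, then
$$G_z(Q)=\Phi(A_0,\dots,A_d)/\operatorname{Nm}z,\tag{10}$$
where $A_i$ is the positively oriented arc from $v_ia_i$ to $v_ib_i$. In particular $|A_0|=\{Mv_0\}$.

Define a $1$-periodic function $\omega$ by
$$\omega(\ell)=\sum_{m\ne0}\frac{\sin\pi m\ell}{\pi m}\Big(\frac{\sin(\pi m/2)}{\pi m}\Big)^d\qquad(0\le\ell\le1).$$

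**Lemma 5.** *For fixed $A_0$ we have $\max\Phi=-\min\Phi=\omega(|A_0|)$. Moreover $\omega(0)=0$, and*
$$\int_0^1\omega=\frac{E_{d+1}}{2^{d+1}(d+1)!},\qquad \max\omega=\omega(\tfrac12)=\frac{E_d}{2^{d+1}d!}.$$

*Proof.* Replacing $A_1$ by its complement changes the sign of $\Phi$, so it suffices to find the maximum.

An even nonnegative function on $\mathbb T$ that is non-increasing on $[0,\frac12]$ is a nonnegative mixture of indicators of arcs centred at $0$. This class is therefore closed under convolution. So for given lengths, $\Phi$ is largest when all arcs are centred. A translation of $A_0$ can be absorbed into $A_1$.

Consider three centred arcs of lengths $\ell,a,b$. By the Fourier series, $\Phi$ is unchanged by $(a,b)\mapsto(1-a,1-b)$. So assume $a+b\le1$ and $b\le a$. Computing an area gives:

- if $\ell\ge a+b$, then $\Phi=(1-\ell)ab\le\ell^2(1-\ell)/4$;
- if $\ell\le a-b$, then $\Phi=\ell b(1-a)\le\ell(1-\ell)^2/4$;
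- otherwise, with $s=a+b$, $\ \Phi=(1-\ell)ab-(s-\ell)^2/4\le\ell(2s-s^2-\ell)/4$.

Thus $\Phi\le\ell(1-\ell)/4$, with equality for $a=b=\frac12$.

For general $d$, choose any two of the centred arcs. The convolution of the others is a nonnegative mixture of centred arcs. Hence replacing the chosen two by half circles does not decrease $\Phi$. Repeating this proves the first assertion, and also $\max\omega=\omega(\frac12)$.

The stated values follow from the classical identity
$$\frac{E_n}{n!}=2\Big(\frac2\pi\Big)^{n+1}\sum_{j\ge0}\frac{(-1)^{j(n+1)}}{(2j+1)^{n+1}}.\qquad∎$$

### Reduction to strong resonances

Put $\delta_0=T^{-d}L^{-1}$, and let $\delta_1\asymp T^{1-d}L^{-3}$ be a power of two. Let
$$\mathcal S=\{z\in\mathcal R:\ \delta_0<|\operatorname{Nm}z|\le\delta_1\}.$$
With probability $1-O(1/L)$, no resonance has $|\operatorname{Nm}z|\le\delta_0$.

Expanding $\widehat{1_Q}$ over the vertices $x$ of $Q$ gives
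$$G_z(Q)=\sum_{m\neq0}(2\pi im)^{-d-1}\sum_x\pm\frac{e(-mx\cdot v(z))}{\operatorname{Nm}z}.$$
Hence $|\sum_{z\in\mathcal R_\delta}G_z(Q)|\ll\sup_\chi|\Sigma_\delta(\chi)|$ for every $Q$.

For the $O(\log L)$ dyadic $\delta$ between $\delta_1$ and $(4/T)^{d-1}$, use the trivial bound. For the larger $\delta$, use Proposition 4. There $y$ runs through a progression of step $1/(d-1)$ in $[2,\log_2T]$, so the bounds sum to $O(\Xi)$. With Proposition 2 we obtain
$$\sup_{M\le N,\,B}\Big|D_M(B)-\sum_{z\in\mathcal S}G_z(Q)\Big|=O_{\mathbb P}(\Xi).\tag{11}$$

### Aligning the phases

Call $z\in\mathcal S$ *isolated* if the following hold:

- all $|k_i|\ge T$, and $P(k)\le NT^{-d-1}$;
- for every other $z'\in\mathcal S$, all the ratios $|k_i/k_i'|$ and $P(k)/P(k')$ lie outside $[1/T,T]$.

If one of $|k_1|,\dots,|k_d|,P(k)$ is confined to an interval $[X,XT^{O(1)}]$, then the sum of $1/P(k)$ over such $k\in\mathcal K$ is $O(T^{d-1}L)$. Applying Lemma 1 in each of the $O(L)$ dyadic ranges of $|\operatorname{Nm}z|$ gives
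$$\mathbb E\sum_{z\in\mathcal S\text{ not isolated}}|\operatorname{Nm}z|^{-1}\ll T^{d-1}L^2+T^dL\cdot\delta_1T^{d-1}L\ll T^d.\tag{12}$$
Also $\mathbb E\sum_{\mathcal S}|\operatorname{Nm}z|^{-1}\ll T^dL$. So errors of size $O(1/L)$ in the phases cost $O_{\mathbb P}(T^d)$ in total.

We use an elementary fact. *Suppose $\xi_1>0$ and $\xi_{j+1}\ge L\xi_j$. For any targets $y_j\in\mathbb T$, every interval of length $2/\xi_1$ contains an $x$ with $\|\xi_jx-y_j\|\le1/L$ for all $j$.* Indeed, an interval of length $2/\xi_j$ contains one of length $2/(L\xi_j)\ge2/\xi_{j+1}$ on which the $j$-th inequality holds.

For each $i\ge1$, apply this fact to the numbers $|k_i|$ of the isolated resonances, once to choose $a_i\in[0,\frac13]$ and once to choose $b_i\in[\frac23,1]$. In this way we can prescribe the arcs $A_1,\dots,A_d$ of all isolated resonances simultaneously, up to $1/L$. By (10), (11), (12) and Lemma 5,
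$$\max_{M\le N}\Big|\Delta_M-\sum_{z\in\mathcal S}\frac{\omega(Mv_0)}{|\operatorname{Nm}z|}\Big|=O_{\mathbb P}(\Xi).\tag{13}$$

The numbers $|v_0|$ of the isolated resonances lie in $[T/(NL),\,1/T]$. Their consecutive ratios are at least $T\delta_0/\delta_1\gg L^2$. So the same fact, followed by rounding, gives an integer $M\in[N/2,N]$ with all their $Mv_0$ within $2/L$ of $0$ modulo $1$. It gives another with all their $Mv_0$ within $2/L$ of $\frac12$. Hence
$$\min_{N/2\le M\le N}\Delta_M=O_{\mathbb P}(\Xi),\qquad \max_{M\le N}\Delta_M=\omega(\tfrac12)\sum_{z\in\mathcal S}|\operatorname{Nm}z|^{-1}+O_{\mathbb P}(\Xi).\tag{14}$$

### The law of large numbers

Let $\phi=\omega$ or $\phi=1$, and put $X=\sum_{z\in\mathcal S}\phi(Nv_0)/|\operatorname{Nm}z|$. If $P(k)\le NT^{-d-1}$, then $N\delta_0/P(k)\ge1$, so by periodicity
$$\int_{\delta_0<P(k)|\theta|\le\delta_1}\phi(N\theta)\frac{d\theta}{|\theta|}=2L\int_0^1\phi+O(\log L).$$
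The other $k$ contribute $O(T^{d-1}L^2)$ to $\mathbb EX$. By Lemma 1 and (1),
$$\mathbb EX=\frac{2^dT^dL}{d!\,\zeta(d+1)}\int_0^1\phi+O(T^d\log L).$$

In the variance of $X$, non-parallel $k,k'$ contribute nothing. The terms $z=z'$ contribute $O(T^d/\delta_0)=O(T^{2d}L)$. By Lemma 1(b), the remaining terms contribute
$$\ll L^2\sum_{k\parallel k'}\frac1{P(k)P(k')}\ll L^2\zeta(d)^2\sum_{k^*}P(k^*)^{-2}\ll L^2.$$
Thus $X=\mathbb EX+O_{\mathbb P}(T^d\sqrt L)$. Together with (13), (14) and Lemma 5, this proves Theorem A. ∎

## 7. Proof of Theorem B

In this section we redefine $P(k)=\prod_j\max(1,|\bar k_j|)$. Then $|\widehat{1_C}(k)|\ll1/P(k)$.

### Counting frequencies

Tile $\mathbb R^d$ by cubes whose side is a small constant times $a$. Each cube contains at most one point $\bar k$ with $a\mid k$. Therefore
$$\sum_{0<|k|\le N^4,\ a\mid k}\frac1{P(k)}\ll(1+O(T/a))^d-1\ll\frac Ta+\Big(\frac Ta\Big)^d.\tag{15}$$

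Call $k$ *regular* if all $|\bar k_j|\ge e^{\sqrt T}$, $P(k)\le Ne^{-\sqrt T}$ and $\gcd k\le T$. Then
$$\sum_{k\text{ irregular},\ P(k)\le N}\frac1{P(k)}=o(T^d).\tag{16}$$
Indeed, failure of either of the first two conditions contributes $O(T^{d-1/2})$. If the first holds, the bound in (15) improves to $e^{-\sqrt T}T/a+(T/a)^d$. The sum of this over $T<a\ll N$ is $O(T)$.

Let $O$ be an orthant and let $F$ be continuous on $\mathbb T^{d+1}$. Then
$$\frac{d!\,|\det A|}{T^d}\sum_{k\text{ regular},\ \bar k\in O,\ a\mid k}\frac{F(y(k))}{P(k)}\longrightarrow a^{-d}\int F\,d\nu_a.\tag{17}$$
To see this, drop the gcd condition by (16). Cut the range of $\bar k$ into boxes on which $P$ is constant up to a factor $1+o(1)$ and whose sides all tend to infinity. On these boxes $y(k)$ equidistributes, by Weyl's criterion.

Multiply (17) by $\mu(a)/a$ and sum over $a$; by (15) the convergence is dominated. This gives
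$$\frac{d!\,|\det A|}{T^d}\sum_{k\text{ regular},\ \bar k\in O}\frac{\kappa(k)F(y(k))}{P(k)}\longrightarrow\int F\,d\nu.\tag{18}$$

In particular $\nu\ge0$. The measures $\nu$ and $\nu_1$ are also the limits of the averages of $\kappa(k)\delta_{y(k)}$ and of $\delta_{y(k)}$ over large cubes. Since $\kappa(k)\ge1/g$ outside a set of density $O(1/g)$, they have the same support. If some $y_j=0$ with $j\ge1$, then $\Psi(y,\cdot)=0$. Otherwise the coefficient of $e(-u)$ in $\Psi(y,u)$ is nonzero. This proves the criterion for $\rho>0$.

### Truncation

Fix $0<\varepsilon<1$. Put $M_k=\varepsilon T^dP(k)$ and
$$U=\sum_{z:\ k\ne0,\ M_k\le N}\widehat{1_{[0,N]}}(v_0)\,\widehat{1_C}(k)\,\psi(M_kv_0).$$

**Lemma 6.** $\displaystyle\limsup_{N\to\infty}T^{-2d}\,\mathbb E|D_N(C)-U|^2\ll\varepsilon.$

*Proof.* The frequencies $|k|>N^4$ of the periodization of $1_C$ have total $L^2$ norm $O(N^{-2})$. They contribute $O(1/N)$ to $D_N(C)$ in $L^2$. By Poisson summation in $p$, the rest of $D_N(C)-U$ is
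$$\sum_{0<|k|\le N^4}\widehat{1_C}(k)\sum_{n\in\mathbb Z}c_k(n)e(nk\cdot\alpha).$$
Here $c_k=1_{[1,N]}-S_{1/M_k}1_{[0,N]}$ if $M_k\le N$, and $c_k=1_{[1,N]}$ otherwise. In both cases, using (2) in the first, we have $\sum_{q\mid n}|c_k(n)|\ll1+M_k/q$ for every $q\ge1$.

Consider the terms with $n=0$. They vanish unless $M_k\le N$, and then $c_k(0)=-\frac12+O(M_k/N)$. So they sum to
$$-\tfrac12\sum_{k\ne0,\ M_k\le N}\widehat{1_C}(k)+O(T^{d-1}).$$
For regular $k$ we have $\widehat{1_C}(k)=\operatorname{sign}(\bar k_1\cdots\bar k_d)F(y(k))/P(k)$ with a fixed continuous $F$. By (16) and (17) the orthants cancel, and these terms total $o(T^d)$.

Now take the mean square of the terms with $n\ne0$. Only pairs with $nk=n'k'$ survive. By symmetry we may take $k=ak^*$ and $k'=\pm bk^*$ with $1\le a\le b$. Then $n$ determines $n'$ and is a multiple of $b/\gcd(a,b)$. Let $\sigma_0$ be the divisor function. Using $P(ak^*)\gg a$ and $\sum_{a\le b}\gcd(a,b)\le b\,\sigma_0(b)$, we bound the mean square by a constant times
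$$\sum_{k^*,\ a\le b}\frac{1+M_{ak^*}\gcd(a,b)/b}{P(ak^*)P(bk^*)}\ll\sum_{0<|k'|\le N^4}\frac{T+\varepsilon T^d\sigma_0(\gcd k')}{P(k')}\ll T^{d+1}+\varepsilon T^{2d}.$$
The last step sums (15) over $a$ and uses $d\ge2$. ∎

### A Poisson limit

Let $\mathcal K^+$ be the set of regular $k$ with $\bar k_1>0$. Put $s_z=T^dv_0\bar k_1\cdots\bar k_d$, so that $M_k|v_0|=\varepsilon|s_z|$ for regular $k$.

**Lemma 7.** *Let $g(s,y,u)$ be Lipschitz on $\mathbb R\times\mathbb T^{d+1}\times\mathbb T$, with $|g|\le1$, and with $g=1$ for $|s|\ge1/\varepsilon$. Then*
$$\mathbb E\prod_{z\text{ primitive},\ k\in\mathcal K^+}g(s_z,y(k),Nv_0)\to\exp\Big(\frac{2^{d-1}}{d!\,|\det A|}\iiint(g-1)\,ds\,du\,d\nu\Big).$$

*Proof.* Constants may now depend on $\varepsilon$ and $g$. Let $g_k(\alpha)$ be the product of the factors belonging to $k$; at most one of them differs from $1$. Define $\bar g_k$ in the same way from $\int_0^1g\,du$.

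Call $k$ *active* if some primitive $(p,k)$ has $|v_0|\le2/M_k$. If $k$ is not active, then $g_k=\bar g_k=1$. Define the *mass* of a set of frequencies to be $\sum1/M_k$. The total mass of $\mathcal K^+$ is $O(1)$. So by Lemma 1, the number $\mathcal N$ of active $k$ satisfies $\mathbb E\mathcal N^2\ll1$.

Attach two times to each $k$:
$$\tau_k=\log(M_k\bar k_1)<\tau_k'=\log(N\bar k_1).$$
Both lie in $(0,2T]$. Confining one of $\tau_k$, $\tau_k'$ or $\tau_k'-\tau_k$ to an interval of length $l\ge1$ leaves mass $O(l/T)$.

Fix an integer $n$, and put $\sigma_j=2Tj/n$ for $0\le j\le n$. Discard $k$ if one of its times is within $\sqrt T$ of some $\sigma_j$, or if both lie in the same interval $(\sigma_{j-1},\sigma_j)$. The discarded mass is $O(1/n)+o(1)$, and this bounds the change in the expectation.

Among the remaining $k$, let $\mathcal A_j$ consist of those with $\tau_k\in(\sigma_{j-1},\sigma_j)$, and $\mathcal B_j$ of those with $\tau_k'\in(\sigma_{j-1},\sigma_j)$. Put
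$$Z_j=\prod_{\tau_k'<\sigma_j}g_k\prod_{\tau_k<\sigma_j<\tau_k'}\bar g_k.$$
Then $Z_0=1$ and $Z_n=\prod g_k$. Let $Z_{j-1}^{(k)}$ be $Z_{j-1}$ without its factor at $k$. Let $\mathcal N_j$ be the number of active $k$ in $\mathcal A_j\cup\mathcal B_j$. Then
$$Z_j-Z_{j-1}=Z_{j-1}\sum_{k\in\mathcal A_j}(\bar g_k-1)+\sum_{k\in\mathcal B_j}Z_{j-1}^{(k)}(g_k-\bar g_k)+O\big(\mathcal N_j(\mathcal N_j-1)\big).$$
By Lemma 1(b), the last term has mean $O(n^{-2})$.

To compute the other means, replace $\alpha$ by $\alpha+h\mathbf a$, where $\mathbf a$ is the first column of $A$, and average over $h\in[0,e^{-\sigma_{j-1}}]$. This preserves expectations, and it replaces $v_0$ by $v_0-h\bar k_1$. It changes $Z_{j-1}$ and each $Z_{j-1}^{(k)}$ by $O(\mathcal Ne^{-\sqrt T})$. As $\mathbb E\mathcal N^2\ll1$, we may freeze these factors at $h=0$ with total error $o(1)$.

Let $k\in\mathcal B_j$. Then $s_z$ moves by $O(e^{-\sqrt T})$, while $Nv_0$ sweeps an interval of length at least $e^{\sqrt T}$. So the $h$-average of $g_k-\bar g_k$ is $O(e^{-\sqrt T})$, and it vanishes unless $k$ is active at $h=0$. These terms contribute $o(1)$.

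Let $k\in\mathcal A_j$, and let $X_k$ be the $h$-average of $\bar g_k-1$. Then
$$\mathbb E|X_k|\ll1/M_k,\qquad \sup|X_k|\ll1/M_k+e^{\sigma_{j-1}-\tau_k}\ll e^{-\sqrt T}.$$
The $X_k$ are pairwise independent for non-parallel $k$, and each line contains at most $T$ elements of $\mathcal K^+$. Hence $\operatorname{Var}\sum_{\mathcal A_j}X_k\ll Te^{-\sqrt T}=o(1)$.

Put $\beta_j=\sum_{\mathcal A_j}\mathbb E(\bar g_k-1)=O(1/n)$. We have shown that
$$\mathbb EZ_j=(1+\beta_j)\,\mathbb EZ_{j-1}+O(n^{-2})+o(1).$$
Iterating, and restoring the discarded frequencies, gives
$$\mathbb E\prod_{\mathcal K^+}g_k=\exp\Big(\sum_{\mathcal K^+}\mathbb E(\bar g_k-1)\Big)+O(1/n)+o(1).$$
By Lemma 1(a),
$$\mathbb E(\bar g_k-1)=\frac{\kappa(k)}{T^dP(k)}\iint\big(g(s,y(k),u)-1\big)\,ds\,du.$$
Apply (18) to the $2^{d-1}$ orthants with $\bar k_1>0$, and let $n\to\infty$. ∎

### Conclusion

By (16) and Lemma 1, the following holds with probability $1-o(1)$: every $z$ with $k\ne0$, $M_k\le N$ and $|v_0|\le1/M_k$ has regular $k$ and satisfies $|v_0|\ge1/(TM_k)$.

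On this event, group the terms of $U$ as multiples $mz$ of primitive vectors with $k\in\mathcal K^+$. The cutoff at $mz$ is $\psi(\varepsilon|m|^{d+1}s_z)$. It vanishes unless $|m|^{d+1}\le T$, and in that case $M_{mk}\le N$ holds automatically. Therefore
$$\frac U{T^d}=\sum_{z\text{ primitive},\ k\in\mathcal K^+}F_\varepsilon(s_z,y(k),Nv_0),\qquad F_\varepsilon(s,y,u)=\frac{|\det A|}s\sum_{m\ne0}\psi(\varepsilon|m|^{d+1}s)\Psi_m(y,u).$$

The function $F_\varepsilon$ is real, odd in $s$, and $O(1/|s|)$ uniformly in $\varepsilon$. It is Lipschitz on $|s|\ge\eta$ for every $\eta>0$. Altering $e^{i\xi F_\varepsilon}$ on $|s|\le\eta$, with values in the unit disc, changes both sides of Lemma 7 by $O(\eta)$. So that lemma applies to $g=e^{i\xi F_\varepsilon}$, and
$$\mathbb Ee^{i\xi U/T^d}\to\exp\Big(\frac{2^{d-1}}{d!\,|\det A|}\iiint\big(\cos(\xi F_\varepsilon)-1\big)\,ds\,du\,d\nu\Big).$$
As $\varepsilon\to0$, the exponent tends to $-\rho|\xi|$, by dominated convergence and the identity $\int_{\mathbb R}(1-\cos(c/s))\,ds=\pi|c|$. Lemma 6 now completes the proof of Theorem B. ∎
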